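\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\fram}{\mathfrak{m}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\piet}{\pi_1^{\textnormal{\'et}}}
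\newcommand{\piloc}{\pi_1^{\mathrm{loc}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Fundamental groups of $F$-pure and log canonical singularities]{On the local fundamental groups of $F$-pure and log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely presented group is the fundamental group of the link of a five-dimensional isolated log canonical singularity with trivial canonical class. This answers a question of J.~Koll\'ar. In every positive characteristic, the same equations define an $F$-pure singularity whose local \'etale fundamental group is the profinite completion of the given group.
\end{abstract}

\maketitle

\section{Introduction}

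This paper is about the finite covers of a singularity $(X,x)$ that are \'etale away from $x$. They are classified by the \emph{local \'etale fundamental group} $\piloc(X,x)$. Over $\bC$, this is the profinite completion of the fundamental group of the link of $x$. For arbitrary singularities there is nothing to say about these groups: Kapovich and Koll\'ar showed that every finitely presented group comes from the link of an isolated singularity \cite{KK14}. For mild singularities, they are small. The group of a complex log terminal singularity is finite by work of Xu and Braun \cite{Xu14,Bra21}. In characteristic $p$, the group of a strongly $F$-regular singularity is finite of order prime to $p$ by work of Carvajal-Rojas, Schwede, and Tucker \cite{CRST18}.

The last result comes from a transformation rule: along a cover that is \'etale in codimension one, the $F$-signature gets multiplied by the degree. Carvajal-Rojas and St\"abler extended this rule from strongly $F$-regular rings to \emph{$F$-pure} ones, with the splitting ratio in place of the $F$-signature \cite[Theorem C]{CRS23}. One is thus led to ask what $F$-purity implies about $\piloc(X,x)$. The characteristic zero counterpart of $F$-purity is log canonicity, and there the question is due to Koll\'ar \cite{Kol11}: is there any restriction on the fundamental group of the link of a log canonical singularity?

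Let us review what is known. In dimension two, the groups are virtually solvable. Koll\'ar found three-dimensional examples whose groups are cyclic extensions of surface groups \cite{Kol11}. Figueroa and Moraga realized the surface groups themselves in dimension three, where they also excluded the free groups of rank at least two. In dimension four, they realized the fundamental groups of $3$-manifolds embedded in $\bR^4$, among them all free groups \cite{FM23}. For the analogous global question there are strong restrictions. Projective Calabi--Yau varieties and pairs with log terminal singularities have virtually abelian fundamental groups \cite{FGSW26,BF26}.

Our main result is that locally there is no restriction, even for isolated singularities with trivial canonical class. We write $\widehat{\Gamma}$ for the profinite completion of a group $\Gamma$.

\begin{theoremA}[Theorem \ref{thm.Main}]
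Let $\Gamma$ be a finitely presented group, $k$ be an algebraically closed field, and $d\geq 5$. There is a normal affine $d$-dimensional variety $X$ over $k$ with a closed point $x$ such that:
\begin{enumerate}[(a)]
\item $X\smallsetminus\{x\}$ is smooth, $\omega_X\cong\sO_X$, and $X$ is log canonical;
\item if $\Char k>0$, then $X$ is $F$-pure;
\item $\piloc(X,x)\cong\widehat{\Gamma}$;
\item if $k=\bC$, then the link of $x$ has fundamental group $\Gamma$.
\end{enumerate}
\end{theoremA}

Part (c) describes the full \'etale fundamental group and not only a tame or prime-to-$p$ quotient. Part (d) does not follow from (c), as $\Gamma$ need not be residually finite.

The singularities in Theorem A are usually not Cohen--Macaulay. This is unavoidable: in characteristic $p$, Artin--Schreier theory shows that depth at least four forces the first two cohomology groups of $\piloc(X,x)$ with coefficients in $\bF_p$ to vanish. The corresponding condition on $\Gamma$ turns out to be sufficient. It even suffices for being both $F$-pure and $F$-rational, a combination that is equivalent to strong $F$-regularity for Gorenstein rings.

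\begin{theoremB}[Theorem \ref{thm.CM}]
In the situation of Theorem A, suppose that $H_1(\Gamma,k)=H_2(\Gamma,k)=0$.
\begin{enumerate}[(a)]
\item If $d\geq 7$, then $X$ can be chosen to be Gorenstein.
\item If $d\geq 8$ and $\Char k>0$, there is a $d$-dimensional isolated singularity over $k$ that is $F$-pure and $F$-rational and has local \'etale fundamental group $\widehat{\Gamma}$.
\end{enumerate}
\end{theoremB}

For finite groups, this gives a necessary and sufficient condition; see Corollary \ref{cor.Finite}. We do not know whether all finitely presented groups come from log canonical singularities of dimension four.

The construction is short. We find a smooth projective toric variety $P$ and split its boundary into two parts $D_1=\{s_1=0\}$ and $D_2=\{s_2=0\}$ so that $W=D_1\cap D_2$ has fundamental group $\Gamma$. By adjunction, $\omega_W$ is trivial for any such splitting. Inside the total space of a very negative line bundle on $P$, with fiber coordinate $t$, we consider the variety $Y$ given by
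\[
s_1=tf_1,\qquad s_2=tf_2
\]
for general $f_1,f_2$. Then $X$ is obtained by contracting the divisor $W=\{t=0\}$ of $Y$. This is carried out in Sections \ref{sec.Toric} and \ref{sec.Construction}. Most of the work goes into showing that covers of $X\smallsetminus\{x\}$ cannot ramify along $W$. Wild ramification is excluded in Section \ref{sec.Tameness}, by a maximum principle for the poles of logarithmic derivatives. Tame ramification is excluded in Section \ref{sec.FundamentalGroups}, using the nodes of $Y$ and the choice of the line bundle.

Several ideas come from earlier work. Building a singularity around a prescribed reducible exceptional divisor, and using the resulting nodes to compare meridians, is Koll\'ar's method \cite{Kol11,KK14}. Toric components and hypersurfaces of Euclidean space appear in \cite{FM23}. What is new here is to take for $W$ a complete intersection of two halves of a toric boundary. It does not have normal crossings, but it exists for every $\Gamma$. The equations of $Y$ have the shape of the toric degenerations in \cite{Gro05}, except that $D_1$ and $D_2$ are not required to be nef. The link between tameness and logarithmic differential operators is due to Kindler \cite{Kin15}, and our maximum principle is in the spirit of Kedlaya's subharmonicity of Swan conductors \cite{Ked11}.

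\section{Preliminaries}

We collect the facts about finite covers, Frobenius splittings, and differential operators that we use.

\begin{convention}
We work over an algebraically closed field $k$. If $\Char k=p>0$, we write $F$ for the Frobenius morphism and $q$ for a power of $p$. A \emph{Galois cover} of a normal variety is its normalization in a finite Galois extension of its function field. For a closed point $x$ of a normal variety $X$ of dimension at least two, $\piloc(X,x)$ is the \'etale fundamental group of the punctured spectrum of the henselization of $\sO_{X,x}$. Base points are omitted.
\end{convention}

\subsection{Purity}
A cover is \emph{tame} along a prime divisor if, over its generic point, the ramification indices are invertible in $k$ and the residue field extensions are separable.

\begin{theorem}\label{thm.Purity}
Let $g\colon Z\to Y$ be a Galois cover of a normal variety.
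\begin{enumerate}[(a)]
\item \textnormal{(\cite[X, 3.4]{SGA2})} Suppose that $Y$ is a local complete intersection whose singular locus has codimension at least three. If $g$ is \'etale in codimension one, then it is \'etale.
\item \textnormal{(\cite[Theorem 3.3]{Moc99}, \cite[\S4, \S7]{Ill02})} Let $y\in Y$ be a closed point and $D\subset Y$ be a reduced divisor. Suppose that, \'etale locally at $y$, the pair $(Y,D)$ is the product of an affine space with an affine toric variety and its boundary, taken at the torus fixed point. Let $\Lambda$ be the character lattice. If $g$ is \'etale outside $D$ and tame along $D$, then over the henselization at $y$ each component of $Z$ is obtained by adjoining the monomials of a lattice $\Lambda'\supset\Lambda$, of finite index invertible in $k$, and normalizing.
\end{enumerate}
\end{theorem}

When $Y$ and $D$ are smooth, part (b) is Abhyankar's lemma. We also need the topological form of (a), due to Hamm and L\^e \cite{HL90}: removing a closed analytic subset of codimension at least three from a connected complex space that is a local complete intersection does not change its fundamental group.

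\subsection{$F$-purity and $F$-rationality}\label{sec.FSing}
Suppose that $\Char k=p>0$ and let $(R,\fram)$ be the local ring of a closed point on a normal $d$-dimensional variety. It is \emph{$F$-pure} if some $\varphi\in\Hom_R(F_*R,R)$ sends $1$ to a unit. It is \emph{$F$-rational} if it is Cohen--Macaulay and the tight closure $0^*$ of zero in $H^d_\fram(R)$ vanishes. The module $0^*$ is stable under Frobenius, and it has finite length if the singularity is isolated; see \cite{Smi97}.

On a smooth variety $V$, maps $\varphi\colon F_*\sO_V\to\sO_V$ correspond to sections of $\omega_V^{1-p}$. If the section is divisible by the $(p-1)$-th power of the equation of a divisor $H$, then $\varphi$ preserves the ideal of $H$. If $H$ is also smooth, the induced map on $H$ corresponds to the residue of the section. On a smooth projective toric variety, the $(p-1)$-th power of the equation of the boundary defines a splitting up to a nonzero scalar. See \cite[\S1.3, \S1.4]{BK05}.

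By Hara and Watanabe \cite[\S3]{HW02}, a normal $\mathbb{Q}$-Gorenstein singularity is log canonical if it is $F$-pure. The same holds in characteristic zero if a dense set of its reductions to positive characteristic are $F$-pure.

\subsection{Logarithmic differential operators}\label{sec.LogOperators}
Let $W$ be a simple normal crossings divisor on a smooth variety $Y$. Let $\sD_r$ be the sheaf of logarithmic differential operators of order at most $r$ on $(Y,W)$, viewed as a left $\sO_Y$-module; see \cite{Kin15}. In \'etale coordinates $z_1,\dots,z_d$ with $W=\{z_1\cdots z_a=0\}$, it has a basis of products of the divided power operators $z_i^{j}\partial_i^{[j]}$ for $i\leq a$ and $\partial_i^{[j]}$ for $i>a$. The quotient $\sD_r/\sD_{r-1}$ is the $r$-th divided power of $T_Y(-\log W)$. Nefness of vector bundles on a complete curve is preserved by extensions, tensor products, and divided powers in every characteristic; see \cite{Bar71}. Hence, if $T_Y(-\log W)$ is nef on a complete curve, so are all tensor powers of all the $\sD_r$.

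Differential operators extend uniquely to \'etale covers and to finite separable extensions $E$ of the function field. Suppose that $\Char k=p>0$. Then
\begin{equation}\label{eqn.Eigenspaces}
E=\bigoplus_{\alpha\in(\bZ/q)^d}E^q\cdot z^\alpha .
\end{equation}
For $j<q$, the operator $z_i^j\partial_i^{[j]}$ acts on $E^q\cdot z^\alpha$ as the scalar $\binom{\alpha_i}{j}$. These binomial coefficients form a basis for the functions $\bZ/q\to\bF_p$. Therefore, the projections onto the summands of \eqref{eqn.Eigenspaces} are logarithmic differential operators.

\section{Complete intersections in a toric boundary}\label{sec.Toric}

In this section, we construct the exceptional divisors. Fix integers $m\geq 2$ and $n\geq 2m+1$, and a finite connected simplicial complex $Q$ of dimension at most $m$. A complete simplicial fan in $\bR^{n+1}$ determines a triangulation of the sphere $S^n$. Recall that a subcomplex is \emph{full} if it contains every simplex all of whose vertices it contains.

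\begin{lemma}\label{lem.Fan}
There is a smooth projective fan in $\bR^{n+1}$ whose triangulation $T$ of $S^n$ has a full subcomplex $T_1$ homeomorphic to $Q$. The subcomplex with the same support is full in every simplicial subdivision of this fan.
\end{lemma}
\begin{proof}
Embed $Q$ in $\bR^n\times\{1\}$ by placing its vertices at rational points in general position, and let $\widetilde{Q}$ be the cone over the image. Choose finitely many rational linear hyperplanes, including the coordinate ones, such that the cone over each simplex of $Q$ is an intersection of half-spaces bounded by them. They define a fan in which $\widetilde{Q}$ is a union of cones. This fan is projective, being the normal fan of a zonotope. After a barycentric subdivision, the fan is simplicial and the subfan supported on $\widetilde{Q}$ is full.

Fullness says that each cone of the fan meets $\widetilde{Q}$ in a single face, and so in a convex set. It follows that a cone of any subdivision lies in $\widetilde{Q}$ if its rays do. This proves the last statement. Finally, both barycentric subdivision and toric resolution can be achieved by star subdivisions, which preserve projectivity \cite[\S11.1]{CLS11}.
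\end{proof}

We treat two cases at once. The case $c=2$ gives Theorem A and Theorem B(a), and the case $c=1$ gives Theorem B(b).

\begin{setup}\label{set.Toric}
Let $P$ be the toric variety of a fan as in Lemma \ref{lem.Fan}. Write its boundary as $D_1+D_2$, where $D_1$ is the sum of the divisors given by the vertices of $T_1$. Let $\chi\colon|T|\to[0,1]$ be the simplicial map sending the vertices of $T_1$ to $0$ and all other vertices to $1$. Fix $c\in\{1,2\}$, put $d=n+2-c$, and set
\[
(W,M)=\begin{cases}\big(D_1,\ |T_1|\big)&\text{if }c=1,\\ \big(D_1\cap D_2,\ \chi^{-1}(1/2)\big)&\text{if }c=2.\end{cases}
\]
Then $W$ is a reduced local complete intersection of dimension $d-1$, and its components $W_j$ are smooth projective toric varieties. A \emph{double orbit} is a torus orbit of codimension one in $W$ that lies on two components of $W$. It lies on two components of $D_i$ for exactly one $i\leq c$, which we call its \emph{type}.

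We single out one component $W_0$. After blowing up a torus fixed point of $W_0$, which Lemma \ref{lem.Fan} allows, we may and do assume that $\Pic W_0$ has rank at least two.
\end{setup}

\begin{lemma}\label{lem.M}
Work in Setup \ref{set.Toric}. Then $M$ is connected and $\pi_1(M)\cong\pi_1(Q)$. If $Q$ has the $k$-homology of a point, then $H^i(M,k)=0$ for $0<i<d-1$, and also for $i=d-1$ when $c=1$.
\end{lemma}
\begin{proof}
This is clear for $c=1$, so let $c=2$. Since $T_1$ is full, $\chi^{-1}(0)=|T_1|$, and $N=\chi^{-1}[0,1/2]$ is a regular neighborhood of $|T_1|$ in $S^n$ \cite[Chapter 3]{RS72}. Thus, $N$ is a compact orientable $n$-manifold with boundary $M$, it is homotopy equivalent to $Q$, and $N\smallsetminus|T_1|\cong M\times(0,1/2]$. The codimension of $|T_1|$ in $N$ is at least $m+1\geq 3$, so the first statement follows by general position. If $N$ has the $k$-homology of a point, Lefschetz duality shows that $M$ has the $k$-homology of a sphere of dimension $n-1=d-1$.
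\end{proof}

\begin{proposition}\label{prop.W}
Work in Setup \ref{set.Toric}.
\begin{enumerate}[(a)]
\item Any two components of $W$ are joined by a chain of components in which consecutive ones share a double orbit.
\item $\piet(W)$ is the profinite completion of $\pi_1(Q)$. If $k=\bC$, then $\pi_1(W(\bC))\cong\pi_1(Q)$.
\item $H^i(W,\sO_W)\cong H^i(M,k)$ for all $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $c=1$, the components and the double orbits of $W$ correspond to the vertices and the edges of $M$, and the nerve of the covering $\{W_j\}$ is $T_1$.

If $c=2$, call a simplex of $T$ \emph{mixed} if it has vertices both in and outside $T_1$. The orbits in $W$ correspond to the mixed simplices $\sigma$. The space $M$ is a polyhedral complex with cells $\sigma\cap M$, and the vertices of this cell correspond to the mixed edges of $\sigma$. Once again, components and double orbits correspond to vertices and edges of $M$. A set of components has a common point if and only if the corresponding vertices lie in a common cell. Hence, the nerve of $\{W_j\}$ equals the nerve of the covering of $M$ by the open stars of its vertices. A nonempty intersection of such stars is the open star of a cell and so is contractible.

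In both cases, we obtain (a) from the connectedness of $M$, and the nerve of $\{W_j\}$ is homotopy equivalent to $M$. Each nonempty intersection of components of $W$ is a smooth projective toric variety. It is therefore connected and simply connected, and its structure sheaf has no higher cohomology. By descent along $\coprod W_j\to W$ \cite[IX, 4.12]{SGA1}, finite \'etale covers of $W$ are the same as finite covers of the nerve. Together with van Kampen's theorem over $\bC$ and Lemma \ref{lem.M}, this gives (b). Part (c) follows from the Mayer--Vietoris resolution of $\sO_W$, which is exact because the $W_j$ are locally coordinate subspaces.
\end{proof}

\section{Construction of the singularities}\label{sec.Construction}

We start by choosing the conormal bundle of $W$.

\begin{lemma}\label{lem.L}
Work in Setup \ref{set.Toric}. There is an ample line bundle $L$ on $P$ such that:
\begin{enumerate}[(a)]
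\item $L(D_1)$ and $L(D_2)$ are very ample;
\item for all $r\geq1$, we have $H^i(W,L^r)=0$ if $i>0$ and $H^i(W,L^{-r})=0$ if $i<d-1$;
\item $L|_{W_0}$ is not divisible in $\Pic W_0$ by any integer greater than one.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be ample on $P$. Choose a basis $\epsilon_1,\epsilon_2,\dots$ of the lattice $\Pic W_0$ such that $A|_{W_0}$ is a multiple of $\epsilon_1$. Every toric prime divisor of $W_0$ is cut out by one of $P$, so $\epsilon_2$ lifts to some $A'\in\Pic P$. Then $L=A^{a}\otimes A'$ satisfies (c) for all $a$. For $a\gg0$, it is ample and satisfies (a). It also satisfies (b), by Fujita's vanishing theorem \cite{Fuj83} for $\sO_W$ and $\omega_W$ and by Serre duality.
\end{proof}

\begin{setup}\label{set.Y}
Work in Setup \ref{set.Toric} and fix $L$ as in Lemma \ref{lem.L}. Let $V=\Spec_P\bigoplus_{r\geq0}L^r$. We identify $P$ with the zero section and suppress pullbacks along $V\to P$ from the notation. The zero section is cut out by the tautological section $t\in H^0(V,L^{-1})$. Let $s_i\in H^0(P,\sO_P(D_i))$ be an equation of $D_i$. For $i\leq c$, choose general sections $f_i\in H^0(P,L(D_i))$ and set
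\[
Y=\{s_i=tf_i\text{ for all }i\leq c\}\subset V .
\]
Then $Y\cap P=W$ as schemes. The natural map from $V$ to the affine cone over $(P,L)$ is proper, contracts $P$, and is an isomorphism elsewhere. Hence, $X=\Spec H^0(Y,\sO_Y)$ is of finite type and $\rho\colon Y\to X$ is proper. As $W$ is connected, $\rho$ maps it to a point $x$, and $Y\smallsetminus W\cong X\smallsetminus\{x\}$. We write $(R,\fram)$ for $\sO_{X,x}$. We freely replace $X$ by an affine neighborhood of $x$ and $Y$ by its preimage.

Let $B\subset W$ be the union of the orbits of codimension at least two in $W$ and, for each $i\leq c$, the zero loci of $f_i$ on the double orbits of type $i$.
\end{setup}

\begin{proposition}\label{prop.Y}
Work in Setup \ref{set.Y}. After shrinking $X$, the following hold.
\begin{enumerate}[(a)]
\item $Y$ is a local complete intersection of dimension $d$, and $W$ is a reduced Cartier divisor on it with $\sO_Y(-W)\cong L$.
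\item $B$ is closed of codimension at least three in $Y$. Outside $B$, the variety $Y$ is smooth and $W$ has simple normal crossings.
\item Every double orbit contains a point at which $Y$ is \'etale locally the product of $\{x_1x_2=tz\}\subset\mathbb{A}^4$ with an affine space, the point being the origin and $W$ being $\{t=0\}$.
\end{enumerate}
In particular, $Y$ and $X$ are normal varieties and $X\smallsetminus\{x\}$ is smooth.
\end{proposition}

We refer to the points in (c) as \emph{nodes}.

\begin{proof}
Along $W$, the equations $t$ and $s_i-tf_i$ for $i\leq c$ form a regular sequence, since $W$ has codimension $c+1$ in $V$. This gives (a) near $W$.

Let $v\in V\smallsetminus P$, and trivialize the line bundles near its image in $P$. Suppose that $Y$ passes through $v$ and is not smooth of dimension $d$ there. Then the $c$ functions $s_i-tf_i$ vanish at $v$, and the $c\times(n+1)$ matrix with rows $ds_i-t\,df_i$ has rank less than $c$. Since very ample bundles separate $1$-jets, these conditions have codimension $c+(n+2-c)=\dim V$ in the space of all $(f_i)$. For general $(f_i)$ there are thus only finitely many such $v$, and we remove them by shrinking $X$.

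The variety $Y$ is smooth wherever its Cartier divisor $W$ is. So it remains to look at a point of a double orbit $O$, of type $i$ say. If $c=2$, the equation of $Y$ with the other index cuts out a smooth hypersurface $H\subset V$ near this point. If $c=1$, put $H=V$. Inside $H$, the variety $Y$ is given by $x_1x_2=tf_i$, where $x_1,x_2,t$ are part of a system of coordinates on $H$ and cut out $O$. Where $f_i\neq0$, we see that $Y$ is smooth and $W=\{x_1x_2=0\}$. By Bertini's theorem, $f_i$ cuts out a smooth divisor on $O$, which is nonempty because $\dim O=d-2>0$. At its points, $z=f_i$ is a further coordinate. This proves (b) and (c). Normality follows from Serre's criterion.
\end{proof}

\begin{proposition}\label{prop.FPure}
Work in Setup \ref{set.Y}. If $\Char k=p>0$, then $W$ is Frobenius split and $R$ is $F$-pure. If $c=2$, then in every characteristic $\omega_X\cong\sO_X$ and $X$ is log canonical.
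\end{proposition}
\begin{proof}
We have $\omega_V^{-1}\cong L^{-1}(D_1+D_2)$. Suppose that $\Char k=p>0$, and put $f_2=0$ if $c=1$. The section
\[
\big(t\,(s_1-tf_1)(s_2-tf_2)\big)^{p-1}\in H^0(V,\omega_V^{1-p})
\]
defines a map $\varphi\colon F_*\sO_V\to\sO_V$. It preserves the ideal of each of the three factors, hence also the ideals of $P$, $Y$, and $W$. The induced map on $P$ is given by $(s_1s_2)^{p-1}$, so it is a splitting up to a scalar; see \S\ref{sec.FSing}. Thus, $W$ is Frobenius split and $\varphi(1)$ restricts to a nonzero constant on $W$. Taking global sections on $Y$, we get a map $F_*\sO_X\to\sO_X$ sending $1$ to a unit at $x$.

If $c=2$, adjunction gives $\omega_Y\cong L\cong\sO_Y(-W)$. Then $\omega_X$ is trivial on $X\smallsetminus\{x\}$ and so on $X$. In positive characteristic, $X$ is log canonical because it is $F$-pure. In characteristic zero, spread out the construction over a finitely generated subring of $k$. The previous paragraph applies to the reductions at all closed points of a dense open set, so $X$ is log canonical as well.
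\end{proof}

\begin{proposition}\label{prop.LocalCohomology}
Work in Setup \ref{set.Y}. Then
\[
H^{i+1}_\fram(R)\cong H^i(M,k)\quad\text{for }1\leq i\leq d-2 .
\]
If $\Char k=p>0$ and $H^i(M,k)=0$ for $1\leq i\leq d-1$, then $R$ is $F$-rational.
\end{proposition}
\begin{proof}
For $r\in\bZ$, consider the exact sequences
\begin{equation}\label{eqn.PoleOrder}
0\to\sO_Y\big((r-1)W\big)\to\sO_Y(rW)\to L^{-r}|_W\to0 .
\end{equation}
Let $i>0$. As $-W$ is $\rho$-ample, $H^i(Y,\sO_Y(rW))=0$ for $r\ll0$. By Lemma \ref{lem.L}(b), the same holds for all $r<0$. Proposition \ref{prop.W} then gives $H^i(Y,\sO_Y)\cong H^i(W,\sO_W)\cong H^i(M,k)$. On the other hand,
\[
H^{i+1}_\fram(R)\cong H^i(Y\smallsetminus W,\sO_Y)=\varinjlim_{r\geq0}H^i\big(Y,\sO_Y(rW)\big).
\]
By \eqref{eqn.PoleOrder} and Lemma \ref{lem.L}(b), the transition maps are bijective for $i\leq d-2$. This proves the first statement.

For $i=d-1$, the transition maps are injective. So $H^d_\fram(R)$ is filtered by pole order $r\geq0$, with graded pieces $H^{d-1}(W,L^{-r})$. Suppose that $\Char k=p>0$. Since $W$ is Frobenius split, Frobenius maps the $r$-th graded piece injectively into the $pr$-th one. Hence, the Frobenius iterates of an element of positive pole order have unbounded pole order. The module $0^*$ has finite length and is Frobenius stable, so it lies in $H^{d-1}(Y,\sO_Y)\cong H^{d-1}(M,k)$. Under our hypothesis, $0^*=0$, and the normal ring $R$ is Cohen--Macaulay by the first statement.
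\end{proof}

\section{Tameness of finite covers}\label{sec.Tameness}

The following criterion is independent of the construction above. It uses differential operators of all orders to bound the poles of first derivatives.

\begin{theorem}\label{thm.Tame}
Suppose that $\Char k=p>0$. Let $Y\to X$ be a proper birational morphism of normal varieties with $X$ affine. Let $W=\sum W_j$ be a reduced Cartier divisor on $Y$ that is contracted to a point and such that $\sO_Y(-W)|_W$ is ample. Let $Y^\circ\subset Y$ be the open set where $Y$ is smooth and $W$ has simple normal crossings. Suppose that through a general point of each $W_j$ there passes a complete curve $C\subset W_j\cap Y^\circ$ on which $T_{Y^\circ}(-\log W)$ is nef. Then every Galois cover $g\colon Z\to Y$ that is \'etale over $Y\smallsetminus W$ is tame along every $W_j$.
\end{theorem}
\begin{proof}
Let $E$ be the function field of $Z$. Choose a finite Galois stable set $S$ of generators of $H^0(Z,\sO_Z)$ as a module over $H^0(X,\sO_X)$. It spans $E$ over the function field of $Y$. Let $\eta_j$ be the generic point of $W_j$. For $b\in E$, let $w_j(b)$ be the minimum of $v(b)$ over the valuations $v$ of $E$ extending $\ord_{W_j}$. Consider the sheaves $\sD_r$ on $Y^\circ$ from \S\ref{sec.LogOperators}.

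\begin{claim}\label{cla.NoPoles}
We have $w_j(\delta(a))\geq0$ for all $j$, all $r$, all $\delta\in\sD_{r,\eta_j}$, and all $a\in S$.
\end{claim}
\begin{proof}[Proof of claim]
Fix $r$, and let $\beta_j$ be the maximum of $-w_j(\delta(a))$ over $\delta\in\sD_{r,\eta_j}$ and $a\in S$. It is a rational number, as $\sD_r$ is coherent. Choose $l$ with $\beta_l$ maximal, and suppose for a contradiction that $\beta_l>0$. Let $a\in S$ attain $\beta_l$. Choose an integer $N>0$ such that $\Theta=\sum_jN\beta_jW_j$ has integer coefficients. Consider
\[
\Psi\colon g^*\sD_r^{\otimes N}\to g^*\sO_{Y^\circ}(\Theta),\qquad\delta_1\otimes\dots\otimes\delta_N\mapsto\delta_1(a)\cdots\delta_N(a).
\]
This linear map is regular over $Y^\circ\smallsetminus W$, where $g$ is \'etale. It is regular over each $\eta_j$ by the definition of $\Theta$. Since $Z$ is normal, it is a morphism of vector bundles on $g^{-1}(Y^\circ)$. By the choice of $a$, it is nonzero at a general point of some divisor lying over $W_l$.

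Let $C\subset W_l\cap Y^\circ$ be a curve as in the statement through the image of such a point. Let $C'$ be a curve over $C$ through the point itself. Then $\Psi|_{C'}$ is a nonzero map from a nef bundle to a line bundle, and so $\Theta\cdot C\geq0$. However, $N\beta_lW-\Theta$ is effective and does not involve $W_l$, so its support does not contain $C$. Therefore,
\[
\Theta\cdot C\leq N\beta_l\,(W\cdot C)<0,
\]
which is a contradiction.
\end{proof}

Now fix $j$ and write $w=w_j$ and $A=\sO_{Y,\eta_j}$. The integral closure of $A$ in $E$ is $A'=\{w\geq0\}$, and its Jacobson radical is $\{w>0\}$. Choose a uniformizer $z_1$ of $A$ and units $z_2,\dots,z_d$ lifting a separating transcendence basis of the residue field. These are \'etale coordinates at $\eta_j$. Set $\theta_i=z_i\,\partial/\partial z_i$.

\begin{claim}\label{cla.Derivations}
We have $w(\theta_i(b))\geq w(b)$ for all $b\in E$ and all $i$.
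\end{claim}
\begin{proof}[Proof of claim]
Choose $N$ with $z_1^NA'\subset A\cdot S$. Multiplication by an element of $A$ followed by a logarithmic operator is again a logarithmic operator. So Claim \ref{cla.NoPoles} shows that every logarithmic operator, of any order, maps $z_1^NA'$ into $A'$.

Let $b\neq0$, and write $b=\sum_\alpha b_\alpha$ with $b_\alpha\in E^p\cdot z^\alpha$ and $\alpha\in(\bZ/p)^d$. For a power $q$ of $p$, set $u=N-\lfloor q\,w(b)\rfloor$. Then
\[
\sum_\alpha z_1^{u}\,b_\alpha^q=z_1^u\,b^q\in z_1^NA' .
\]
The terms on the left lie in distinct summands of the decomposition \eqref{eqn.Eigenspaces} for $pq$. The projections onto these summands are logarithmic operators, so each term lies in $A'$. That is,
\[
q\,w(b_\alpha)\geq\lfloor q\,w(b)\rfloor-N .
\]
Letting $q\to\infty$ gives $w(b_\alpha)\geq w(b)$. The claim follows as $\theta_i(b)=\sum_\alpha\alpha_ib_\alpha$.
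\end{proof}

Let $A''$ be the localization of $A'$ at a maximal ideal, with residue field $\kappa$ and ramification index $e$ over $A$. By Claim \ref{cla.Derivations}, the $\theta_i$ preserve $A''$ and its maximal ideal. They are thus linear forms on the module $\Omega_{A''}(\log)$ of differentials with logarithmic poles along the closed point, which is free of rank $d$. Since $\theta_i(\dlog z_h)$ is $1$ for $i=h$ and $0$ otherwise, the forms $\dlog z_1,\dots,\dlog z_d$ are a basis of this module. In the residue sequence
\[
0\to\Omega_{\kappa/k}\to\Omega_{A''}(\log)\otimes\kappa\to\kappa\to0,
\]
their residues are $e,0,\dots,0$. Hence, $p\nmid e$, and $dz_2,\dots,dz_d$ form a basis of $\Omega_{\kappa/k}$. The latter implies that $\kappa$ is separable over the residue field of $A$.
\end{proof}

\begin{corollary}\label{cor.Tame}
Work in Setup \ref{set.Y}, allowing $X$ to be replaced by a connected affine \'etale neighborhood of $x$ with a single point over $x$. Then every Galois cover of $Y$ that is \'etale over $Y\smallsetminus W$ is tame along every $W_j$.
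\end{corollary}
\begin{proof}
We may assume that $\Char k>0$. Since $B\cap W_j$ has codimension at least two in $W_j$, a general complete intersection curve $C\subset W_j$ avoids $B$. Let $\Delta_j$ be the divisor cut out on $W_j$ by the other components of $W$. On $W_j\smallsetminus B$, there is an exact sequence
\[
0\to\sO_{W_j}\to T_Y(-\log W)|_{W_j}\to T_{W_j}(-\log\Delta_j)\to0 .
\]
As $\Delta_j$ is a toric divisor, the vector fields of the torus action are sections of the last bundle, and they generate it on the open orbit. This bundle is therefore nef on $C$, and so is the middle one. Now apply Theorem \ref{thm.Tame}.
\end{proof}

\section{Local fundamental groups}\label{sec.FundamentalGroups}

\subsection{The \'etale fundamental group}
We show next that the tame ramification is trivial too.

\begin{theorem}\label{thm.Etale}
Work in Setup \ref{set.Y}. Then $\piloc(X,x)\cong\piet(W)$.
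\end{theorem}
\begin{proof}
Let $Y^h$ be the base change of $Y$ to the henselization of $R$. It is proper over a henselian local ring and its closed fiber has support $W$. So $\piet(W)\cong\piet(Y^h)$ by \cite[Tag 0A48]{Stacks}. As $Y^h$ is normal and connected, the map
\[
\piloc(X,x)=\piet(Y^h\smallsetminus W)\to\piet(Y^h)
\]
is surjective. For injectivity, we must show that every connected Galois \'etale cover of $Y^h\smallsetminus W$ extends to an \'etale cover of $Y^h$. Such a cover is defined over an \'etale neighborhood of $x$, by which we replace $X$. Thus, we are given a Galois cover $g\colon Z\to Y$ that is \'etale over $Y\smallsetminus W$, and we must prove that it is \'etale.

By Corollary \ref{cor.Tame}, $g$ is tame along each $W_j$. Let $e_j$ be its ramification index there. Say that $g$ is \emph{standard} at a point of $W$ if, over an \'etale neighborhood of this point, it is a disjoint union of copies of the cover $\sO_Y[t^{1/e}]$. Here $t$ is a local equation of $W$ and $e$ is invertible in $k$. This is an open condition, and it implies that $e_j=e$ for all components $W_j$ through the point. By Abhyankar's lemma, $g$ is standard at the smooth points of $W$.

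\begin{claim}
The cover $g$ is standard at every node.
\end{claim}
\begin{proof}[Proof of claim]
The variety $\{x_1x_2=tz\}$ is toric with boundary $\{tz=0\}$, and its character lattice $\Lambda$ has basis $x_1,x_2,t$. By Theorem \ref{thm.Purity}(b), each local component of $Z$ is given by a lattice $\Lambda'\supset\Lambda$. The boundary divisors $\{x_1=z=0\}$ and $\{x_2=z=0\}$ are not contained in $W$. So $g$ is unramified along them, which means that their orders of vanishing take integer values on $\Lambda'$. In our basis, these orders are the first two coordinates. Hence, $\Lambda'$ has basis $x_1,x_2,t^{1/e}$ for some $e$. As $W$ is reduced, $\sO_Y[t^{1/e}]$ is already normal. This proves the claim.
\end{proof}

Each double orbit contains a node by Proposition \ref{prop.Y}(c). By Proposition \ref{prop.W}(a), all the $e_j$ are then equal to a single integer $e$. Moreover, the open set $W_0^\circ\subset W_0$ where $g$ is standard has a complement of codimension at least two. In particular, $W_0^\circ$ is simply connected by purity, and $\Pic W_0^\circ=\Pic W_0$.

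Let $W_Z$ be the reduced preimage of $W$. Over the standard locus, it is a Cartier divisor with $eW_Z=g^*W$, and it is \'etale over $W$. So the inclusion of $W_0^\circ$ in $Y$ lifts to $Z$. Pulling back $\sO_Z(-W_Z)$ along this lift gives an $e$-th root of $L|_{W_0^\circ}$. By Lemma \ref{lem.L}(c), $e=1$.

Thus, $g$ is \'etale in codimension one. It is then \'etale by Proposition \ref{prop.Y} and Theorem \ref{thm.Purity}(a).
\end{proof}

\subsection{The fundamental group of the link}
Over $\bC$, the same geometry controls infinite covers as well.

\begin{theorem}\label{thm.Link}
Work in Setup \ref{set.Y} with $k=\bC$. Then the fundamental group of the link of $x$ is isomorphic to $\pi_1(W(\bC))$.
\end{theorem}
\begin{proof}
Let $\sN\subset Y(\bC)$ be the preimage of a small open ball around $x$. It is homotopy equivalent to $W(\bC)$, and $\sN\smallsetminus W$ is homotopy equivalent to the link. By Proposition \ref{prop.Y} and the theorem of Hamm and L\^e, $\pi_1(\sN\smallsetminus B)\cong\pi_1(\sN)$. Since $\sN\smallsetminus B$ is a manifold, the map $\pi_1(\sN\smallsetminus W)\to\pi_1(\sN\smallsetminus B)$ is surjective, and its kernel is normally generated by the meridians of the $W_j$. It suffices to show that these are trivial.

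The complement of $\{t=0\}$ in the cone $\{x_1x_2=tz\}$ is $\bC^2\times\bC^*$, with coordinates $x_1,x_2,t$. Hence, the complement of $W$ in a small neighborhood of a node has fundamental group $\bZ$, detected by the winding number of $t$. At a nearby normal crossings point of $W$, the meridians of the two branches are therefore equal in $\pi_1(\sN\smallsetminus W)$. The complement of $B$ in a double orbit is connected, so this holds at every double point of $W$ outside $B$. By Proposition \ref{prop.W}(a), all meridians are conjugate to the meridian $\mu$ of $W_0$.

The manifold $W_0$ is simply connected and $H^2(W_0,\bZ)=\Pic W_0$. By Lemma \ref{lem.L}(c) and the Hurewicz theorem, there is a smooth map $h\colon S^2\to W_0$ with $\deg h^*\sO_Y(W)=1$. We may assume that $h$ avoids $B$, which has real codimension at least four in $W_0$, and that $h$ is transverse to the double orbits. Remove from $S^2$ small discs around the preimages of the double orbits, and one further disc. The normal bundle of $W_0$ is trivial over the remaining planar surface. So we may push this surface off $W$, and $\mu$ commutes with all loops on it.

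Each boundary circle becomes a small loop in $\sN\smallsetminus W$ near a smooth or a double point of $W$. By the second paragraph, it represents $\mu^a$, where $a$ is the winding number along it of a local equation of $W$. Up to sign, the sum of these numbers is the intersection number of $h$ with $W$, which is $1$. The product of the boundary loops of a planar surface is trivial. Therefore, $\mu=1$.
\end{proof}

\subsection{Realization of finitely presented groups}
We can now prove the theorems of the introduction.

\begin{theorem}\label{thm.Main}
Let $\Gamma$ be a finitely presented group and $d\geq5$. There is a normal affine $d$-dimensional log canonical variety $X$ over $k$, smooth outside a point $x$, with $\omega_X\cong\sO_X$ and $\piloc(X,x)\cong\widehat{\Gamma}$. It is $F$-pure if $\Char k>0$. If $k=\bC$, the link of $x$ has fundamental group $\Gamma$.
\end{theorem}
\begin{proof}
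Let $Q$ be a triangulation of the $2$-complex of a finite presentation of $\Gamma$. Work in Setup \ref{set.Y} with $m=2$, $n=d$, and $c=2$. The statements about the singularities of $X$ are Propositions \ref{prop.Y} and \ref{prop.FPure}. The fundamental groups are given by Theorems \ref{thm.Etale} and \ref{thm.Link} together with Proposition \ref{prop.W}(b).
\end{proof}

\begin{theorem}\label{thm.CM}
Let $\Gamma$ be a finitely presented group with $H_1(\Gamma,k)=H_2(\Gamma,k)=0$.
\begin{enumerate}[(a)]
\item If $d\geq7$, the variety in Theorem \ref{thm.Main} can be chosen to be Gorenstein.
\item If $d\geq8$ and $\Char k>0$, there is a $d$-dimensional $F$-pure and $F$-rational variety $X$ over $k$, smooth outside a point $x$, with $\piloc(X,x)\cong\widehat{\Gamma}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $Q'$ be the $2$-complex of a finite presentation of $\Gamma$, so that $H_1(Q',k)=0$. By Hopf's exact sequence
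\[
\pi_2(Q')\otimes k\to H_2(Q',k)\to H_2(\Gamma,k)\to0,
\]
the vector space $H_2(Q',k)$ has a basis represented by spheres. Attaching $3$-cells along them gives a finite complex with fundamental group $\Gamma$ and the $k$-homology of a point; compare \cite{KK14}. Let $Q$ be a homotopy equivalent finite simplicial complex of dimension at most $m=3$.

For (a), work in Setup \ref{set.Y} with $n=d$ and $c=2$. The proof of Theorem \ref{thm.Main} applies. Moreover, $R$ is Cohen--Macaulay by Lemma \ref{lem.M} and Proposition \ref{prop.LocalCohomology}, and so Gorenstein. For (b), take $n=d-1$ and $c=1$. Then $R$ is $F$-pure by Proposition \ref{prop.FPure} and $F$-rational by Lemma \ref{lem.M} and Proposition \ref{prop.LocalCohomology}. Its local \'etale fundamental group is given by Theorem \ref{thm.Etale} and Proposition \ref{prop.W}(b).
\end{proof}

\begin{corollary}\label{cor.Finite}
Suppose that $\Char k=p>0$. For a finite group $G$, the following are equivalent.
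\begin{enumerate}[(a)]
\item $H^1(G,\bF_p)=H^2(G,\bF_p)=0$.
\item $G\cong\piloc(X,x)$ for an isolated Cohen--Macaulay singularity of dimension at least four.
\item The same holds for an isolated Gorenstein $F$-pure singularity of dimension at least four.
\item The same holds for an isolated $F$-pure and $F$-rational singularity of dimension at least four.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{thm.CM}, (a) implies (c) and (d), each of which implies (b). Assume (b), and let $U$ be the punctured spectrum of the henselization $R^h$ of $\sO_{X,x}$. Then $H^1(U,\sO_U)=H^2(U,\sO_U)=0$, and $F-1$ is surjective on $H^0(U,\sO_U)=R^h$. The Artin--Schreier sequence gives $H^1(U,\bF_p)=H^2(U,\bF_p)=0$. For $i\leq2$, the group $H^i(G,\bF_p)$ injects into $H^i(U,\bF_p)$. This gives (a).
\end{proof}

We close by comparing these examples with the transformation rules mentioned in the introduction.

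\begin{remark}
Let $R$ be the local ring in Theorem \ref{thm.Main}, with $\Char k>0$. The map $\varphi$ in the proof of Proposition \ref{prop.FPure} generates $\Hom_R(F_*R,R)$, as its divisor on $Y$ is supported on $W$. It also preserves $\fram$. Hence, the splitting prime of $R$ is $\fram$ and its splitting ratio is $1$. In the rule of \cite[Theorem C]{CRS23}, the degree of a cover is replaced by the degree of the residue field extension at the splitting prime. Here that residue field is $k$. So, whenever the rule applies, it reads $1=1$ and puts no bound on the degree.
\end{remark}

\begin{example}
Let $\Char k=p>0$ and let $\ell\neq p$ be an odd prime. The free product $\Gamma=\bZ/\ell*\bZ/\ell$ satisfies the hypothesis of Theorem \ref{thm.CM} and contains a nonabelian free subgroup of finite index. Let $R^h$ be the henselization of the resulting $F$-pure and $F$-rational singularity. It has a finite cover, \'etale on the punctured spectrum, whose local fundamental group is free profinite of rank at least two. This cover has nontrivial $\bZ/p$-torsors on its punctured spectrum, so its depth is two. By contrast, such covers of a strongly $F$-regular singularity are again strongly $F$-regular, and there are only finitely many of them \cite{CRST18}.
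\end{example}

\end{document}
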